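\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\title{Discontinuity growth of random products of interval exchange maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathbb{T}^1}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\maketitle

\begin{abstract}
Let $g_n$ be a product of $n$ independent interval exchanges with a common symmetric, finitely supported law. We show that the expected number of discontinuities of $g_n$ is either bounded, or between $c\sqrt n$ and $Cn^\beta$ for some $\beta<1$, or of order $n/\log n$, or of order $n$. This extends Novak's dichotomy from cyclic groups to all finitely generated groups of interval exchanges. The gaps are sharp: all four cases occur, and every power $n^\alpha$ with $1/2\le\alpha\le1$ is attained.
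\end{abstract}

\section{Introduction}

An interval exchange is a right-continuous bijection of the circle $\T^1\cong[0,1)$ which is a translation on each member of a finite partition into intervals. These maps form a group $\mathcal E$. For $f\in\mathcal E$, write $d(f)$ for the number of points of $\T^1$ at which $f$ is discontinuous.

Novak {\bf\cite{Nov}} proved that the sequence $d(f^n)$ is either bounded or of linear growth. Dahmani, Fujiwara and Guirardel {\bf\cite{DFG13}} gave another treatment of this dichotomy. It was extended to affine interval exchanges by Guelman and Liousse {\bf\cite{GL}}, and to piecewise continuous maps by Cornulier {\bf\cite{Cor}}. It is also known that a subgroup of $\mathcal E$ on which $d$ is bounded is virtually abelian {\bf\cite{Cor}}. The growth rates in these results are those of a single map. Here we consider an arbitrary finitely generated group.

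Let $\mu$ be a finitely supported probability measure on $\mathcal E$ which is symmetric, meaning that $\mu(f)=\mu(f^{-1})$. Let $S$ be its support and let $G=\langle S\rangle$. For independent maps $f_1,f_2,\ldots$ with law $\mu$, put
\[ d_\mu(n)=\mathbb E\, d(f_n\cdots f_2f_1). \]
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ and all large values of the variable, and $a\asymp b$ if $a\lesssim b\lesssim a$. The main result is that intermediate growth does occur for $d_\mu$, but that three ranges of growth rates are forbidden.

\begin{thm}\label{main}
For any symmetric, finitely supported probability measure $\mu$ on $\mathcal E$, exactly one of the following holds:
\begin{itemize}
\item[(a)] $d$ is bounded on $G$;
\item[(b)] $\sqrt n\lesssim d_\mu(n)\lesssim n^\beta$ for some $\beta<1$;
\item[(c)] $d_\mu(n)\asymp n/\log n$;
\item[(d)] $d_\mu(n)\asymp n$.
\end{itemize}
The order of growth of $1+d_\mu(n)$ depends only on $G$.
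\end{thm}

This theorem contains Novak's dichotomy. Indeed, let $\mu$ be uniform on $\{f,f^{-1}\}$. If the subadditive sequence $d(f^n)$ does not grow linearly, then it is $o(n)$. Hence $d_\mu(n)=o(\sqrt n)$, and (a) holds.

The next result, proved in Section 5, shows that neither bound in (b) can be improved.

\begin{thm}\label{real}
All four cases of Theorem \ref{main} occur. Moreover, let $\varphi$ be a positive function on $[1,\infty)$ such that $\varphi(t)/\sqrt t$ is nondecreasing and $\varphi(t)/t^\beta$ is nonincreasing for some $\beta<1$. Then $d_\mu(n)\asymp\varphi(n)$ for some symmetric, finitely supported $\mu$.
\end{thm}

In particular, the exponents $\alpha$ for which $d_\mu(n)\asymp n^\alpha$ is possible form exactly the set $\{0\}\cup[1/2,1]$. The two ends of the interval behave differently. The rate $\sqrt n(\log n)^s$ occurs for every $s\ge0$, whereas $n/(\log n)^s$ occurs only for $s=0$ and $s=1$. We do not determine which less regular functions occur in case (b), and we do not treat nonsymmetric laws.

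Theorem \ref{main} is deduced from a statement about orbits. An \emph{orbit graph} of $G$ has a $G$-orbit in $\T^1$ as its vertex set, with $x$ adjacent to $s(x)$ for $s\in S$. For a graph $\Gamma$ of bounded degree and a vertex $x$, define
\begin{gather*}
\En(u)=\sum_{\text{edges }\{y,y'\}}(u(y)-u(y'))^2,\\
\cp_n(\Gamma,x)=\inf\left\{\|u\|^2+n\En(u):\ u \text{ finitely supported},\ u(x)=1\right\},
\end{gather*}
where $\|\cdot\|$ is the $\ell^2$ norm.

\begin{thm}\label{orbits}
Let $\Gamma$ be an orbit graph of a finitely generated subgroup of $\mathcal E$. Then $\Gamma$ is quasi-isometric to $\Z^m$ for some $m\ge2$, or else $\cp_n(\Gamma,x)\lesssim n^\beta$ for some $\beta<1$.
\end{thm}

The division of orbits into lattice-like and tree-like ones belongs to the theory of systems of isometries, developed by Rips, by Gaboriau, Levitt and Paulin {\bf\cite{GLP}}, and by Gaboriau {\bf\cite{Gab96}}, {\bf\cite{Gab97}}. The new part of Theorem \ref{orbits} is the power saving, which is proved in Section 3. It must hold on every orbit, since only the orbits of discontinuities affect $d_\mu$. It does not follow from volume growth, since a tree of polynomial growth may be transient.

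Random walks on these graphs were studied by Juschenko, Matte Bon, Monod and de la Salle {\bf\cite{JMMS}}. They showed that a finitely generated subgroup of $\mathcal E$ with recurrent orbit graphs is amenable, and applied this to groups of rational rank at most two. A graph with $\cp_n=o(n)$ is recurrent, so their criterion gives the following.

\begin{cor}
A finitely generated subgroup of $\mathcal E$ is amenable if none of its orbit graphs is quasi-isometric to $\Z^m$ with $m\ge3$.
\end{cor}

\section{Discontinuity Growth and Capacity}

We begin with some standard properties of capacity.

\begin{lem}\label{cap}
Let $\Gamma$ be a connected graph of bounded degree.
\begin{itemize}
\item[(i)] The order of growth of $\cp_n(\Gamma,x)$ is unchanged if $u$ is instead required to equal $1$ on any fixed nonempty finite set. It is a quasi-isometry invariant, denoted $\cp_n(\Gamma)$.
\item[(ii)] $\cp_n(\Z^m)$ has order $\sqrt n$, $n/\log n$ and $n$ for $m=1$, $m=2$ and $m\ge3$, respectively.
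\item[(iii)] Let $\Gamma'$ be an infinite component of $\Gamma$ minus finitely many edges, and let $x\in\Gamma'$. If every ball of radius $R\ge1$ in $\Gamma$ has at least $V$ vertices, then $\cp_n(\Gamma',x)\ge c\min(V,n/R)$, with $c>0$ independent of $n,R,V$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $F$ be finite and let $u(x)=1$. Either $u\ge1/2$ on $F$, or $\En(u)$ is bounded below by a positive constant. Replace $u$ by $\min(1,2u)$ in the first case and by $1_F$ in the second. Composition with a quasi-isometry increases norm and energy by bounded factors.

(ii) The number $n/\cp_n(\Z^m,0)$ is a diagonal entry of $(1/n+\Delta)^{-1}$, where $\Delta$ is the graph Laplacian. It has the order of $\int_{[-\pi,\pi]^m}(1/n+|\theta|^2)^{-1}d\theta$.

(iii) For a suitable constant $C$, the $R$-ball about a vertex at distance $R+C$ from $x$ in $\Gamma'$ contains no end of a deleted edge. It is thus a ball of $\Gamma$. If $u(x)=1$, then either $u\ge1/2$ on this ball, or $\En(u)\ge 1/(8R+4C)$ by the Cauchy--Schwarz inequality along a path.
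\end{proof}

As in {\bf\cite{Cor}}, we express $d$ by means of a commensurated set. Let $g_-$ be the left-continuous version of $g$. The group $G$ acts on $Y=\T^1\times\T^1$ by $g(x,y)=(g_-(x),g(y))$. If $A\subset Y$ is the diagonal, then
\[ d(g)=|A\setminus g^{-1}A|=\tfrac12\|1_A\circ g-1_A\|^2, \]
because $d(g)=d(g^{-1})$. Make $Y$ a graph by joining $z$ to $s(z)$ for $s\in S$. Only finitely many edges join $A$ to its complement; call them \emph{crossing edges}. Put
\[ K(n)=\inf\left\{\|u-1_A\|^2+n\En(u):\ u-1_A\text{ finitely supported}\right\}. \]

\begin{lem}\label{K}
$d_\mu(n)\lesssim K(n)\lesssim 1+d_\mu(n)$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the span of $1_A$ and the finitely supported functions, and let $Pu=\sum_s\mu(s)\,u\circ s$. For $u,v\in\mathcal F$ the function $(1-P)v$ has finite support, and
\[ D(u,v):=\langle u,(1-P)v\rangle=\tfrac12\sum_s\mu(s)\langle u\circ s-u,\,v\circ s-v\rangle. \]
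Thus $D(u,u)$ is comparable to $\En(u)$. The operator $P$ is symmetric for $D$, and
\[ 0\le D(u,(1-P)u)=\|(1-P)u\|^2\le 2D(u,u). \]
Hence $P$ induces a self-adjoint contraction of the Hilbert space defined by $D$. Let $\nu_u$ be the spectral measure of $u$, which has mass $D(u,u)$. For $g_n=f_n\cdots f_1$,
\begin{equation}\label{spec}
\tfrac12\,\mathbb E\|u\circ g_n-u\|^2=\langle u,(1-P^n)u\rangle=\int_{-1}^1(1+t+\cdots+t^{n-1})\,d\nu_u(t).
\end{equation}
This is at most $nD(u,u)$. Since $\|1_A\circ g-1_A\|\le2\|u-1_A\|+\|u\circ g-u\|$, the first inequality follows.

For the second, let $\nu=\nu_{1_A}$, $q(t)=((1+t)/2)^n$ and $u=q(P)1_A$. Then
\[ \|u-1_A\|^2+nD(u,u)=\int\left(\frac{(1-q)^2}{1-t}+nq^2\right)d\nu\lesssim\int\min\left(n,\frac1{1-t}\right)d\nu. \]
On $[0,1]$ the last integrand is comparable to the integrand in \eqref{spec}. On $[-1,0]$ both lie between $0$ and $1$.
\end{proof}

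\begin{defn}
A $G$-orbit $O\subset Y$ is \emph{essential} if $O\cap A$ and $O\setminus A$ are both infinite.
\end{defn}

The infimum $K(n)$ is the sum of the corresponding infima $K_O(n)$ over the finitely many orbits $O$ which contain a crossing edge. If $O$ is not essential, a constant function shows that $K_O$ is bounded. If no orbit is essential, then $A$ differs from an invariant set by a finite set, so $d$ is bounded on $G$.

The projection $p(x,y)=y$ is equivariant, so it maps each orbit in $Y$ onto an orbit graph.

\begin{prop}\label{ess}
Let $O$ be essential and let $\Gamma=p(O)$. There are infinite components $\Gamma_1,\Gamma_2$, possibly equal, of $\Gamma$ minus a finite set of edges such that
\[ \min_i\cp_n(\Gamma_i)\lesssim K_O(n)\lesssim\cp_n(\Gamma). \]
\end{prop}

\begin{proof}
Let $v$ be finitely supported on $\Gamma$ and equal to $1$ at the projections of the ends of the crossing edges in $O$. Put $u=1-v\circ p$ on $O\cap A$ and $u=0$ on $O\setminus A$. Since $p$ is injective on $A$, we have $\|u-1_A\|\le\|v\|$ and $\En(u)\le\En(v)$ on $O$. This proves the upper bound.

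Let $F$ be the set of projections of crossing edges, and let $Z_1=O\cap A$ and $Z_2=O\setminus A$. Each $Z_i$ is infinite with finite boundary, so it contains arbitrarily large balls of $O$. These project onto balls of the infinite graph $\Gamma$. We may therefore choose $z_i\in Z_i$ with $p(z_i)$ in an infinite component $\Gamma_i$ of $\Gamma-F$. Given a competitor $u$ for $K_O(n)$, define
\[ w_i(x)=\Big(\sum_{z\in Z_i,\ p(z)=x}(u(z)-1_A(z))^2\Big)^{1/2},\qquad x\in\Gamma_i. \]
If $\{x,s(x)\}$ is an edge of $\Gamma_i$, then $s$ matches the points of $Z_i$ over $x$ with those over $s(x)$. The triangle inequality gives $\En(w_i)\le\En(u)$, and clearly $\|w_i\|\le\|u-1_A\|$. Either $w_i(p(z_i))\ge1/3$ for some $i$, or $u(z_1)-u(z_2)\ge1/3$. In the latter case $n\En(u)\gtrsim n\gtrsim\cp_n(\Gamma_1)$. Both cases give the lower bound.
\end{proof}

\section{Band systems without cycles}

\begin{defn}
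A \emph{band system} consists of a finite directed graph $\mathcal G$, a bounded interval $I_v\subset\R$ for each vertex $v$, and, for each edge $e$ from $v$ to $v'$, an interval $I_e\subset I_v$ and a number $\tau_e$ with $I_e+\tau_e\subset I_{v'}$. All intervals are nonempty and of the form $[a,b)$. The \emph{size} of the system is the total number of vertices and edges of $\mathcal G$.

The \emph{graph} $\Gamma$ of the system has vertices $(v,t)$ for $t\in I_v$, and edges $(e,t)$ for $t\in I_e$, where $(e,t)$ joins $(v,t)$ to $(v',t+\tau_e)$. The system is \emph{acyclic} if $\Gamma$ has no cycles, loops and double edges being counted as cycles.
\end{defn}

If the size is at most $M$, then $\Gamma$ has degree at most $2M$, and its balls of radius $R$ have at most $M(2R+1)^M$ vertices. The aim of this section is the following estimate.

\begin{prop}\label{forest}
For every $M$ there is $C$ with the following property. For every acyclic band system of size at most $M$, every vertex $x$ of its graph and every integer $\rho\ge2$, there is a function $u:\Gamma\to[0,1]$ with $u(x)=1$ and $\En(u)\le1/\rho$ whose support has at most $\rho^C$ points.
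\end{prop}

Choosing $\rho$ near $n^{1/(C+1)}$ gives $\cp_n(\Gamma,x)\lesssim n^{C/(C+1)}$.

\subsection{Pruning}

We use the pruning process of the Rips machine; see {\bf\cite{GLP}}, {\bf\cite{Gab96}}. Fix an acyclic system of size at most $M$. Put $\Gamma^0=\Gamma$, and obtain $\Gamma^{k+1}$ from $\Gamma^k$ by deleting every edge which has an end of degree one. Let $B_k$ be the set of vertices of degree at least three in $\Gamma^k$. These sets decrease with $k$, and each is a finite union of half-open intervals. Put
\[ W=\sum_v\Leb(I_v),\qquad H=\max_e|\tau_e|, \]
with $H=0$ if there are no edges.

\begin{lem}\label{small}
If $R\ge M$, then $\Leb(B_R)\le\min(W/R,\,C_MH)$, where $C_M$ depends only on $M$.
\end{lem}

\begin{proof}
Let $U_k$ be the set of non-isolated vertices of $\Gamma^k$ and $P_k$ the set of vertices of degree one. Let $m_e$ be the measure of the set of $t$ with $(e,t)\in\Gamma^k$. Take a finite subset $Q$ of the group generated by the $\tau_e$. For each $t\in\R$, the points of $U_k$ with coordinate in $t+Q$ span a finite forest, which has no more edges than vertices. Integration over $t$ gives
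\[ \sum_e|Q\cap(Q-\tau_e)|\,m_e\le|Q|\Leb(U_k). \]
Letting $Q$ run through a F\o lner sequence, we get $\sum m_e\le\Leb(U_k)$. The mean degree on $U_k$ is thus at most two, and so $\Leb(B_k)\le\Leb(P_k)$. The sets $P_k$ are disjoint, which gives the bound $W/R$.

Next suppose that $t$ is farther than $(M+2)H$ from the endpoints of all the $I_e$. Let $\mathcal G_t\subset\mathcal G$ consist of all vertices and of the edges $e$ with $t\in I_e$. Within distance $M+1$ of $(v,t)$, the projection of $\Gamma$ to $\mathcal G$ is a local isomorphism to $\mathcal G_t$. Hence the degree of $(v,t)$ in $\Gamma^M$ equals the degree of $v$ after $M$ prunings of $\mathcal G_t$. This degree is not one, since $\mathcal G_t$ has fewer than $M$ edges. It follows that $\Leb(B_R)\le\Leb(P_M)\le C_MH$.
\end{proof}

An \emph{arm} of $\Gamma^R$ is a maximal path without backtracking which starts in $B_R$ and whose interior vertices have degree two. It ends in $B_R$, ends at a leaf, or is infinite. A \emph{family} of arms is a maximal set of arms which are translates of one another and whose initial points fill an interval.

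\begin{lem}\label{bounded}
There is $M'$, depending on $M$ but not on $R$, such that $B_R$ is a union of at most $M'$ intervals and $\Gamma^R$ has at most $M'$ families of arms, each parametrized by a half-open interval.
\end{lem}

\begin{proof}
For real $t$, call $(e,t)$ \emph{two-sided}, \emph{left} or \emph{right} according as $\Gamma^k$ contains the edges $(e,t')$ with $t'$ near $t$ on both sides, on the left only, or on the right only. For a position $z=(v,t)$ with $t\in\R$, let $b,l,r$ count the edges of these three kinds with an end at $z$. The degrees just to the left and right of $z$ are $b+l$ and $b+r$. Put $\psi(0)=0$ and $\psi(j)=|j-2|$ for $j\ge1$, and define
\[ w(z)=\begin{cases} l+r,& b\ge1,\\ \psi(l)+\psi(r),& b=0.\end{cases} \]
Since $\psi(j)\le j$, we have $\sum_z w(z)\le4M$ when $k=0$. We claim that pruning does not increase this sum. Carry out the changes from $\Gamma^k$ to $\Gamma^{k+1}$ in the following order.
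\begin{itemize}
\item[(1)] A two-sided edge loses exactly one side, say the left. At one of its ends $b=1$ and $l=0$, and there $r\ge1$ because the right side survives. At this end $w$ falls from $r$ to $\psi(r+1)=r-1$. At the other end it rises by at most one.
\item[(2)] A two-sided edge loses both sides. Then $w$ rises at neither end.
\item[(3)] A one-sided edge of $\Gamma^k$, say a left edge, disappears. At one of its ends $b=0$ and $l=1$, and there $w$ falls by one. At the other end it rises by at most one.
\end{itemize}
This proves the claim.

Call $z$ \emph{special} if $w(z)>0$ for $\Gamma^R$. There are at most $4M$ special positions. At any other position, either $l=r=0$, or $b=0$ and $l,r\in\{0,2\}$. In particular, the endpoints of $B_R$ are special.

An arm is determined by any one of its oriented edges, so at most $16M^2$ arms contain a special position. Along any other arm, $l=r=0$ at each successive vertex, since the first has degree at least three and the others are entered through two-sided edges. Every finite initial segment of such an arm therefore persists, with its degrees, under small translations in both directions. Cut $B_R$ at the initial points of the exceptional arms. On each resulting half-open interval, the arms leaving in a given direction of $\mathcal G$ are translates of one another.
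\end{proof}

\subsection{Proof of Proposition \ref{forest}}

The plan is to replace the system by the one induced on $B_R$, with the long arms discarded. To separate long from short, it is convenient to argue with sequences.

Suppose that the proposition fails for some $M$. Choose for each $i$ a counterexample to the value $C=i$, with parameter $\rho_i\ge2$. Fix a nonprincipal ultrafilter. For the rest of the proof, all objects are sequences indexed by $i$, and all assertions hold for almost every $i$. A sequence of real numbers is \emph{moderate} if its absolute value is at most $\rho_i^C$ for some fixed $C$. The quotients of moderate integers form a subfield $\mathbb K$ of the ultrapower of $\R$, all of whose elements are moderate. The following claim contradicts the choice of the counterexamples.

\medskip
\noindent\emph{Claim. For any sequence of acyclic systems of bounded size, any vertex $x$ and any moderate integer $\rho\ge1$, there is $u:\Gamma\to[0,1]$ with $u(x)=1$, $\En(u)\le1/\rho$, and support of moderate cardinality.}
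\medskip

Let $M$ now bound the sizes in the claim. We may assume that $\mathcal G$ does not depend on $i$. Normalize the system by translating the intervals $I_v$ so that $\tau_e=0$ on a spanning forest of $\mathcal G$. The intervals belonging to a component of $\mathcal G$ then have connected union, so $H\le W$. If $H=0$, the component of $x$ has at most $M$ points, and its indicator function will do.

Otherwise, let $\delta\ge1$ be the dimension of the $\mathbb K$-span of the $\tau_e$. Define the \emph{complexity} to be $2\delta$ if $W/H$ is moderate and $2\delta+1$ if it is not. Systems with $H=0$ have complexity zero. We induct on the complexity.

Let $\Sigma\le\infty$ be the least support size of a function with $u(x)=1$ and $\En(u)\le1/\rho$, and suppose that $\Sigma$ is not moderate. Choose an integer $R$ which is not moderate and satisfies $R^{2M}\le\Sigma$. We shall bound $\Sigma$ by a moderate multiple of $R^M$, which is a contradiction.

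\medskip
\noindent\emph{The induced system.} Call a family of arms of $\Gamma^R$ \emph{short} if its arms have moderate length, and \emph{long} otherwise. Form a band system whose vertex intervals are the components of $B_R$, with one edge for each pair of mutually reverse short families running from $B_R$ to $B_R$. It is acyclic, and it has bounded size by Lemma \ref{bounded}. Normalize it, and denote its data by primes. Each of its translation numbers is a sum of moderately many terms $\pm\tau_e$, so the new $\mathbb K$-span is contained in the old one. By Lemma \ref{small},
\[ H'\le W'\le\min(W/R,\,C_MH). \]
If the new span is smaller, so is the complexity. If the spans are equal, then $H/H'$ is moderate. In that case $W'/H'\le C_MH/H'$ is moderate, while $W/H\ge RH'/H$ is not, and the complexity is again smaller. Thus the claim holds for the induced system.

\medskip
\noindent\emph{Construction of $u$.} Let $T$ be the component of $x$ in $\Gamma$. If none of its edges survives in $\Gamma^R$, then $T$ has radius at most $R$, and we take $u=1_T$. Otherwise the surviving edges form a subtree $T^R$, and the nearest-point retraction $T\to T^R$ moves points by at most $R$. Composition with this retraction preserves energy and multiplies the size of a support by at most $M(2R+1)^M$. So we may assume that $x\in T^R$, and it suffices to find a suitable function on $T^R$ with moderate support.

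If no point of $B_R$ is within distance $2\rho$ of $x$, use $\max(0,1-\dist(x,\cdot)/(2\rho))$. Otherwise let $y$ be such a point. By induction there is a function $u'$ on $B_R\cap T^R$, with values in $[0,1]$ and support of moderate size $\Sigma'$, such that $u'(y)=1$ and the energy of $u'$ in the induced system is at most $1/(16\rho)$. Extend it to $T^R$ as follows:
\begin{itemize}
\item on short arms between points of $B_R$, interpolate linearly;
\item on short arms ending at a leaf, keep the value constant;
\item on long arms, descend linearly to zero in $32M\rho\Sigma'$ steps from each end in $B_R$.
\end{itemize}
The long arms contribute energy at most $2M\Sigma'/(32M\rho\Sigma')$. The extension $\tilde u$ therefore has energy at most $1/(8\rho)$, and its support is moderate. By the Cauchy--Schwarz inequality along the path from $y$ to $x$, we have $\tilde u(x)\ge1/2$. The function $\min(1,2\tilde u)$ completes the proof. \qed

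\section{Classification of orbit graphs}

The first step below is a form of Gaboriau's construction of independent generators {\bf\cite{Gab97}}. We give the argument because we need to control distances on every orbit.

We also use Imanishi's theorem, in the following form; see {\bf\cite{GLP}}, {\bf\cite{DFG20}}. For a finitely generated $G<\mathcal E$, the circle is partitioned into finitely many invariant sets, each a finite union of half-open intervals, on each of which either all orbits are finite or all orbits are dense.

\begin{proof}[Proof of Theorem \ref{orbits}]
Consider the band system with the single vertex interval $[0,1)$ and one edge $e$ for each translation interval $I_e=[a_e,b_e)$ of each generator. Up to loops and multiple edges, $\Gamma$ is a component of its graph.

Give the edge $(e,t)$ the \emph{weight} $b_e-t$. Order the edges by weight, breaking ties by a fixed ordering of the labels $e$. Call an edge \emph{redundant} if it is the smallest edge of some cycle. The other edges form a forest $\Phi$. A cycle may be translated to the right by any amount less than its smallest weight, and this preserves the order of its edges. So for each $e$, the redundant values of $t$ form a terminal subinterval of $I_e$, possibly empty. Consequently $\Phi$ is the graph of an acyclic band system together with finitely many additional edges, which correspond to the left endpoints of these subintervals.

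For each label $e$ which has a redundant edge, fix one cycle whose smallest edge has label $e$. Choose $\epsilon>0$ below all weights in these cycles, and call an edge \emph{heavy} if its weight exceeds $\epsilon$. A redundant edge which is not heavy is the smallest edge in a translate of one of the chosen cycles. Each other edge of that translate has either the same weight and a later label, or a weight which is larger by at least a fixed positive amount. Replace the edge by the rest of the cycle and repeat. After a bounded number of rounds, we find that the ends of any edge are joined by a path of bounded length whose edges are heavy or belong to $\Phi$.

\medskip
\noindent\emph{Case 1: the heavy edges of $\Gamma$ form components of bounded size.} The ends of a heavy redundant edge are joined by a path of larger edges. By descending induction, $\Phi$ contains a spanning tree of each heavy component. Thus $\Phi\cap\Gamma$ is a spanning tree quasi-isometric to $\Gamma$. It consists of finitely many components of an acyclic system, joined by finitely many edges. Apply Proposition \ref{forest} at $x$ and at the ends of these edges, and take the maximum of the resulting functions. This gives $\cp_n(\Gamma)\lesssim n^\beta$ with $\beta<1$.

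\medskip
\noindent\emph{Case 2: the heavy components of $\Gamma$ do not have bounded size.} There are points $y_i$ and $y_i+\delta_i$ of $\Gamma$ joined by heavy paths, with $0<\delta_i\to0$. Translating these paths shows that, for each $i$, the graph distance $\dist(t,t+\delta_i)$ is bounded for $t\in[y_i,y_i+\epsilon]$. After passing to a subsequence, all these intervals contain a common open interval $J$, in which $\Gamma$ is dense.

Suppose that $y$ and $y+\lambda$ lie in $\Gamma\cap J$. A path between them may be translated by any sufficiently small positive amount. Fix $\delta_i$ smaller than this. If $t$ and $t+\lambda$ lie in $J$, we can move from $t$ into $[y,y+\delta_i)$ by steps $\pm\delta_i$, follow the translated path, and undo the steps. Hence
\begin{equation}\label{hom}
\sup\{\dist(t,t+\lambda):\ t,\,t+\lambda\in J\}<\infty.
\end{equation}

Let $J'$ be the open middle third of $J$, and let $\Lambda$ be the group generated by the differences of points of $\Gamma\cap J'$. It is dense in $\R$ and lies in the group generated by the $\tau_e$, so $\Lambda\cong\Z^{m+1}$ with $m\ge1$. Choose finitely many nonzero differences $\lambda_j$ which generate it. Suppose that $t,t'\in J'$ and that $t'-t$ is a sum of $k$ terms $\pm\lambda_j$. By always taking a step in the direction of $t'$, we can order the terms so that the intermediate points stay in $J$. Then \eqref{hom} gives $\dist(t,t')\le Ck$. Conversely, the word length of $t'-t$ in $\Lambda$ is at most a constant times $\dist(t,t')$, since subgroups of finitely generated abelian groups are undistorted.

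Thus, for $y\in\Gamma\cap J'$, the set $\Gamma\cap J'$ is bi-Lipschitz equivalent to $\{\lambda\in\Lambda:y+\lambda\in J'\}$. Since $|\lambda_1|$ is less than the length of $J'$, the latter set is at finite Hausdorff distance from the kernel of $\Lambda\otimes\R\to\R$. It is therefore quasi-isometric to $\Z^m$.

It remains to see that all of $\Gamma$ is within bounded distance of $J'$. Let $U$ be the piece of Imanishi's partition containing $\Gamma$. Every point of $U$ has a right neighborhood which a single element of $G$ carries into $J'$. Imanishi's theorem also applies to the left-continuous action. That action has a minimal piece with the same closure as $U$, since the two actions share all but countably many orbits. We get the same conclusion for left neighborhoods contained in $U$. By compactness of $\overline U$, finitely many elements of $G$ suffice.

Hence $\Gamma$ is quasi-isometric to $\Z^m$. If $m=1$, then $\cp_n(\Gamma)\asymp\sqrt n$.
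\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If there is no essential orbit, then (a) holds. Otherwise, let $O$ be one of the finitely many essential orbits. Balls of radius $R$ in the infinite graph $p(O)$ have at least $R$ points. Proposition \ref{ess} and Lemma \ref{cap}(iii), with $R=\lceil\sqrt n\,\rceil$, give $K_O(n)\gtrsim\sqrt n$. By Lemma \ref{K},
\begin{equation}\label{sum}
d_\mu(n)\asymp\sum_{O\text{ essential}}K_O(n).
\end{equation}

If $p(O)$ is quasi-isometric to $\Z^m$ with $m\ge2$, then it has one end. The graphs $\Gamma_1,\Gamma_2$ of Proposition \ref{ess} are then cofinite in $p(O)$ and quasi-isometric to it. So $K_O(n)\asymp n/\log n$ if $m=2$, and $K_O(n)\asymp n$ if $m\ge3$. In every other case, Theorem \ref{orbits} gives $K_O(n)\lesssim n^\beta$ with $\beta<1$. The largest term in \eqref{sum} determines which of (b), (c), (d) holds.

Finally, a change of finite generating set changes $\En$, and hence $K$, by a bounded factor.
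\end{proof}

\section{Proof of Theorem \ref{real}}

\subsection{Reduction to orbit graphs}

Let $G_0<\mathcal E$ be finitely generated with all orbits infinite. We first show that an essential orbit can be created without changing the orbit graphs. Choose a generator $s$ and a point $z\ne s(z)$ whose orbit contains no discontinuity of any element of $G_0$. For a sufficiently short interval $J=[z,z')$, let $h$ exchange $J$ and $s(J)$ by $s^{\pm1}$ and fix all other points. Adding $h$ to the generators creates no new adjacencies in the orbit graphs. In $Y$ we have $h(z,z)=(z,s(z))$. The orbit of $(z,z)$ thus contains $(g(z),g(z))$ and $(g(z),gs(z))$ for all $g\in G_0$, and it is essential.

Apply this to a group of rotations isomorphic to $\Z^m$. For $m=1,2,3$ we obtain the rates $\sqrt n$, $n/\log n$ and $n$. Rotations alone give case (a). For the remaining assertion, it suffices to prove the following.

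\begin{prop}\label{trees}
Let $\varphi$ be as in Theorem \ref{real}, with $\varphi(n)\not\asymp\sqrt n$. There are a finitely generated group $G_0<\mathcal E$, a constant $C$, and nondecreasing unbounded sequences $V_k,L_k$ with bounded consecutive ratios, such that:
\begin{itemize}
\item[(i)] $V_k\asymp\varphi(V_kL_k)$;
\item[(ii)] every ball of radius $CL_k$ in an orbit graph has at least $V_k/2$ points;
\item[(iii)] $\cp_n(\Gamma,x)\le C(V_k+n/L_k)$ for all orbit graphs $\Gamma$ and all $x,n,k$.
\end{itemize}
\end{prop}

Indeed, add the generator $h$, and for each $n$ choose $k$ with $V_kL_k\asymp n$. Then \eqref{sum}, Proposition \ref{ess} and Lemma \ref{cap} give $d_\mu(n)\asymp V_k\asymp\varphi(n)$.

\subsection{A family of renormalizable groups}

Our groups are built from the Arnoux--Rauzy algorithm {\bf\cite{AR}}. They are versions of the systems of isometries associated with the Rauzy gasket; see {\bf\cite{DHS}}. The idea of prescribing a growth rate by adjusting a construction scale by scale was used by Amir and Vir\'ag {\bf\cite{AV}} for groups acting on rooted trees.

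Fix $N\ge3$ and a sequence $i_1,i_2,\ldots$ in $\{1,\ldots,N\}$ in which consecutive terms differ and every value occurs infinitely often. There are positive vectors $\lambda^{(k)}\in\R^N$, $k\ge0$, with coordinate sums $\Lambda_k$, such that $\lambda^{(k-1)}$ is obtained from $\lambda^{(k)}$ by replacing coordinate $i_k$ with $\Lambda_k$. To see this, take a limit of solutions of finite length normalized by $\Lambda_0=1$. In the limit $\Lambda_k\ge2^{-k}$, and each coordinate equals some later $\Lambda_j$. Put
\[ a_k=\lambda^{(k)}_{i_k}=2\Lambda_k-\Lambda_{k-1}. \]
The largest coordinate of $\lambda^{(k)}$ is $\lambda^{(k)}_{i_{k+1}}=\Lambda_{k+1}$. Since $i_{k+1}\ne i_k$,
\begin{equation}\label{ineq}
a_k\le\Lambda_{k+1}\le\Lambda_k-a_k.
\end{equation}

For $a>0$, let $I(a)=[-a,a)$, and let $\sigma[a]$ exchange the two halves of $I(a)$ by translation. Write $I_k=I(\Lambda_k)$ and $\sigma_k=\sigma[\Lambda_k]$. For $k\ge1$, let $T_k$ be the graph on $I_k$ whose edges are given by the following $N+1$ involutions:
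\begin{itemize}
\item type $0$: the map $\sigma_k$ on $I_k$;
\item type $i$, for each $i\ne i_k$: the map $\sigma[\lambda_i^{(k)}]$ on $I(\lambda^{(k)}_i)$;
\item type $*$: the map $\sigma_{k-1}$ on $I_k\setminus I(\Lambda_k-a_k)$.
\end{itemize}
The edges of type $*$ are exactly the pairs $\{x,\sigma_{k-1}(x)\}$ contained in $I_k$. Let $G_0$ be generated by these involutions for $k=1$, extended by the identity, with $I_1$ rescaled to $\T^1$. Its orbit graphs are the components of $T_1$.

\medskip
\noindent\emph{Lengths.} By \eqref{ineq}, the edges of type $*$ in $T_k$ have both ends outside $I_{k+1}$. A point of $I_k\setminus I_{k+1}$ has one edge of type $0$, which leads into $I_{k+1}$, possibly one edge of type $*$, and no others. Delete the leaves among these points, and merge each edge of type $*$ with its two neighbors. The result is $T_{k+1}$. Indeed, $\sigma_k\sigma_{k-1}\sigma_k=\sigma[a_k]$ on $I(a_k)$, so the merged edges are the new edges of type $i_k$. The surviving edges of type $0$ become type $*$, those of type $i_{k+1}$ become type $0$, and the others keep their types.

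Thus $T_1$ is a subdivision of $T_k$ with finite trees attached. The length in $T_1$ of an edge of $T_k$ depends only on its type. Denote these lengths by $\ell^0,\ell^i,\ell^*$, and complete the list by setting $\ell^{i_k}=2\ell^0+\ell^*$. A step with index $i$ changes $(\ell^0,\ldots,\ell^N)$ by the rule
\begin{equation}\label{len}
(\ell^0,\ell^i)\longmapsto(\ell^i,\,2\ell^i+\ell^0),
\end{equation}
and the new $\ell^*$ is the old $\ell^0$. Let $L_k$ be the largest of these numbers at stage $k$. Then $L_k\le L_{k+1}\le3L_k$.

\medskip
\noindent\emph{Volumes.} Retract $I_{k-1}$ onto $I_k$ by applying $\sigma_k\sigma_{k-1}$ to $I_{k-1}\setminus I_k$. This carries that set bijectively onto $I_k\setminus I(a_k)$. Let $\pi_k:I_1\to I_k$ be the composite retraction. Define numbers $v^1,\ldots,v^N$, all zero at stage $1$, by letting a step with index $i$ make the replacement
\begin{equation}\label{vol}
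v^i\longmapsto 1+v^1+\cdots+v^N.
\end{equation}
Let $V_k=1+\sum_i v^i$ at stage $k$, so that $V_k\le V_{k+1}\le2V_k$. Then, at stage $k$,
\begin{equation}\label{fiber}
|\pi_k^{-1}(y)|=1+\sum_{i:\ y\notin I(\lambda_i^{(k)})}v^i.
\end{equation}
This follows by induction. At stage $k-1$, the points outside $I_k$ have fibers of size $V_{k-1}$, while the index $i_k$ contributes nothing for points in $I_k$. The step adds $V_{k-1}$ exactly when $y\notin I(a_k)$.

\subsection{Proof of Proposition \ref{trees}}

Normalize $\varphi(1)=1$, and define $\Psi$ by $\Psi(t/\varphi(t))=\varphi(t)$. With $\theta=\beta/(1-\beta)$, the hypotheses on $\varphi$ give
\begin{equation}\label{Psi}
R'/R\le\Psi(R')/\Psi(R)\le(R'/R)^\theta\qquad\text{for }1\le R\le R'.
\end{equation}
Since $\varphi(R\Psi(R))=\Psi(R)$, property (i) will follow if $q_k=V_k/\Psi(L_k)$ stays between two positive constants.

Choose $N\ge3$ with $2^{N-2}\ge3^\theta$. Put $i_1=N$, and build the rest of the sequence from two kinds of block. A \emph{fast block} consists of $N+2$ repetitions of the cycle $1,2,\ldots,N$. A \emph{slow block} is the pair $1,2$. Begin with a fast block. After each block, append a fast block if $q_k<1$ and a slow block otherwise. This makes sense, since \eqref{len} and \eqref{vol} involve only the indices already chosen.

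By \eqref{vol}, one cycle multiplies $V$ by at least $2^{N-1}$. By \eqref{len}, it replaces $\ell^i$ by $2\ell^i+\ell^{i-1}$ for $1\le i\le N$, and $\ell^0$ by $\ell^N$. It therefore multiplies $L$ by a factor between $2$ and $3$, and at least doubles $q$. Moreover, the largest length spreads to all coordinates within $N+1$ cycles. Hence at the end of a fast block, every edge of $T_k$ has length comparable to $L_k$.

Now consider a run of slow blocks beginning at the end $k$ of a fast block, and let $\gamma$ be the golden ratio. The successive values $x_j$ of $\ell^0$ satisfy $x_{j+2}=2x_j+x_{j-1}$. Since $\gamma^3=2\gamma+1$, the lengths $\ell^*,\ell^0,\ell^1,\ell^2$ and the maximum $L_{k+j}$ are all comparable to $\gamma^jL_k$ after $j$ steps. The successive values assigned to $v^1$ and $v^2$ obey the Fibonacci recursion once the constant $1+v^3+\cdots+v^N$ is added to them. Thus $V_{k+j}$ is at most a constant times $\gamma^jV_k$. All these constants depend only on $N$. By \eqref{Psi}, $q$ rises by at most a bounded factor during the whole run.

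Each single block changes $q$ by a bounded factor, so our rule keeps $q_k\asymp1$. This proves (i). An infinite slow run would give $\Psi(L_k)\asymp V_k\lesssim L_k$, and hence $\varphi(n)\asymp\sqrt n$. So there are infinitely many fast blocks, and the sequence defines a group $G_0$. The estimates above also give $\sum_{j\le k}L_j\lesssim L_k$. Therefore $\pi_k$ moves points by $O(L_k)$ in $T_1$, and the trees attached to the subdivision of $T_k$ have depth $O(L_k)$.

For $y\in I_k$, one of $y$ and $\sigma_k(y)$ lies outside $I(a_k)$, by \eqref{ineq}. By \eqref{fiber}, its fiber has at least $V_k/2$ points. This proves (ii).

For (iii), we first show that there are constants $C_0$ and $c>0$ with the following property.
\begin{quote}
$(\dagger)$ Every path without backtracking which has $C_0$ edges in $T_k$ has length at least $cL_k$ in $T_1$.
\end{quote}
Such a path with $m$ edges in $T_k$ contains one with at least $(m-4)/3$ edges in $T_{k+1}$. If $k$ is in or at either end of a fast block, a path with enough edges therefore contains a whole edge from the end of that block, and $(\dagger)$ follows. Suppose that $k$ is inside a slow run. If the path uses an edge of type $*$, $0$, $1$ or $2$, that edge is long enough. Otherwise the path persists unchanged until the start of the next fast block, where the previous case applies.

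By $(\dagger)$, a ball of radius $O(L_k)$ in $T_1$ meets a bounded number of vertices and subdivided edges of $T_k$. The fibers of $\pi_k$ have at most $V_k$ points, so such a ball has $O(V_k)$ points. Given $x$, let $x'$ be the nearest point of the subdivision of $T_k$. Define
\[ u=\max\left(0,\,1-\dist(x',\cdot)/L_k\right) \]
on the subdivision, and extend it to be constant on each attached tree. Then $u(x)=1$ and $\|u\|^2=O(V_k)$. The function varies along $O(L_k)$ edges, by at most $1/L_k$ on each, so $\En(u)=O(1/L_k)$. This proves (iii), and completes the proof of Theorem \ref{real}. \qed

\end{document}
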